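\documentclass[pre,aps,amsmath,amssymb,onecolumn,nofootinbib]{revtex4}
\newcommand\beq{\begin{equation}}
\newcommand\eeq{\end{equation}}
\newcommand\la{\lambda}
\newcommand\ga{\gamma}
\newcommand\De{\Delta}
\newcommand\st[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Kibble-Zurek scaling in interacting spin systems: From equilibrium exponents to unitary dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the heat and the correlations generated when a spin system is driven slowly to a quantum critical point. The Kibble-Zurek argument predicts that both are fixed by equilibrium exponents. We prove this from the Schr\"odinger equation for finite-range interactions, in any dimension $d$ and in the thermodynamic limit, without integrability or a dynamical scaling hypothesis. We assume two ground state bounds, one on the energy gap and one on the specific heat. If $z=1$ and $2-\alpha=(d+1)\nu$ with $0\le\alpha<1$, a ramp $|t/\tau|^r$ leaves no correlations beyond the length $\hat\xi=\tau^{r\nu/(1+r\nu)}$ and a heat density of at most $\hat\xi^{-(d+1)}$, both up to powers of $\ln\tau$. We then obtain matching lower bounds on the heat from one further equilibrium condition. The main step is a many-body adiabatic theorem that remains valid up to the Kibble-Zurek time. Finally, we discuss transverse Ising models. In three dimensions the upper bound $\tau^{-4/3+o(1)}$ for a linear ramp follows from the mean field exponent of the gap alone.
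\end{abstract}
\maketitle

\section{Introduction and the aim of the paper}

Near a quantum critical point (QCP) the energy gap is small and a system responds slowly, so that a coupling cannot be brought to its critical value adiabatically in a finite time. Following Kibble and Zurek \cite{kz}, it was proposed that the resulting excitations obey power laws whose exponents are those of the ground state \cite{zdz,polkovnikov}. This Kibble-Zurek (KZ) scaling is the central non-equilibrium result in the review of Dutta {\it et al.} \cite{review}. It is derived there exactly for models that decouple into two-level systems, as in Ref.~\cite{dziarmaga}. For other models it is obtained by comparing time scales, or by perturbation theory with a scaling ansatz for the matrix elements \cite{polkovnikov,nonlinear,degrandi}.

Later work formulated KZ scaling as a dynamical scaling hypothesis \cite{chandran} and related it to a causal horizon \cite{sadhukhan}. It has been tested numerically in interacting systems in one \cite{hodsagi}, two \cite{schmitt} and three \cite{naik} dimensions. On the rigorous side, adiabatic theorems are now known that are uniform in the volume \cite{bdf,henheik}. They assume a fixed gap and measure the drive by its operator norm. Near a QCP this norm greatly overestimates the effect of the drive, and these theorems do not reach the KZ time. We know of no published proof of KZ scaling for general interacting systems.

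The aim of this paper is to give such a proof, with only equilibrium information as input. The new ingredients are a bound on the driving term by the specific heat, and a way of using this bound one correlation volume at a time. The combination of a finite-volume adiabatic theorem with a Lieb-Robinson bound goes back to Osborne \cite{osborne} and to Ge, Moln\'ar and Cirac \cite{ge}, who used it at a fixed gap. The local generator that we construct plays the role of the quasi-adiabatic generator of Hastings and Wen \cite{hastingswen}.

The plan is as follows. In the rest of this section we introduce the models and the assumptions, recall the KZ argument and state the results. In Sec.~\ref{sec_ad} we prove the adiabatic theorem. In Sec.~\ref{sec_imp} we pass to the impulse region and bound the healing length and the heat. Sec.~\ref{sec_tim} deals with transverse Ising models, and Sec.~\ref{sec_end} points out what remains open. Two appendices contain the finite-volume adiabatic estimate and the specific heat bounds for the Ising models.

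\subsection{Spin models and equilibrium exponents}

We consider spins of finite dimension on a $d$-dimensional torus of even side $L$, with
\beq H(g)=\sum_j (H_j+gV_j),\qquad 0\le g\le 1 . \eeq
Here $H_j$ and $V_j$ are translates of fixed Hermitian operators of finite range. The QCP is at $g=0$, and the ground state of $H(1)$ is a product state $\varphi\otimes\varphi\otimes\cdots$. We denote the ground state by $\psi(g)$, its energy by $E(g)$ and its expectation values by $\langle\cdot\rangle_g$. A box $B$ is a product of $d$ arcs, and may be the whole torus. We write $V_B=\sum_{j\in B}V_j$, and $V$ for the sum over all sites.

We assume that there are constants $\mu>0$, $0\le\alpha<1$, $0<a\le1/2$ and $b>0$ such that, with $\De(g)=ag^\mu$, the following hold whenever $L\ge1/\De(g)$.

\st{(A1) Gap.} For $0<g\le1$ the ground state is unique and the gap is at least $\De(g)$.

\st{(A2) Specific heat.} For $0<g\le a$, every box $B$ and all $|\delta|\le ag$,
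\beq H(g)+\delta V_B\ \ge\ E(g)+\delta\langle V_B\rangle_g-b\,g^{-\alpha}\delta^2|B| . \label{A2}\eeq

In the usual notation $\mu=z\nu$. Eq.~(\ref{A2}) says that a change of the coupling inside a box lowers the energy, beyond first order, by no more than the specific heat $g^{-\alpha}$ allows. For the whole torus it gives $-E''(g)\le2bg^{-\alpha}L^d$.

For the lower bounds we shall use one of two further properties. Each expresses the fact that the correlation length really diverges.

\st{(A3) Twisted boundary conditions.} There is a single-spin unitary $S$, having $\varphi$ as an eigenvector, whose product over all sites commutes with every $H_j$ and $V_j$. For each large $\cal L$ there is a rectangular torus with all sides at least $\cal L$ and one cycle twisted by $S$, on which the ground state energy per site of $H(0)$ exceeds its bulk value by at least $a{\cal L}^{-(d+1)}$.

\st{(A4) Correlation length.} For small $g$ and $L\ge1/\De(g)$, there are two observables of norm at most 1, supported at a distance at least $ag^{-\mu}$ from each other, whose connected correlation in $\psi(g)$ is at least $a$.

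\medskip
In (A3), twisting means that each term crossing a seam is conjugated by $S$ on one side of the seam. In (A4) one may think of the signs of two block spins.

\subsection{Kibble-Zurek scaling}

The system starts in the product state at $t=-\tau$ and is driven to the QCP according to $g(t)=f(|t|/\tau)$, $t\le0$. Here $f$ is non-decreasing, $f(s)=s^r$ for small $s$ with some $r>0$, and $f(s)=1$ for $s\ge1$. We take the ramp to be switched on smoothly, in the sense that
\beq |f^{(k)}(s)|\le D^k(k!)^2f(s)/s^k \qquad(k\ge1,\ s>0) \label{ramp}\eeq
for some constant $D$. Such functions are obtained from the standard cutoff built out of $e^{-1/s}$. The state at time $t$ is $\Psi(t)$. The excess energy density and the heat density are
\beq q(t)=\lim_{L\to\infty}L^{-d}\big[\langle\Psi(t)|H(g(t))|\Psi(t)\rangle-E(g(t))\big],\qquad Q=q(0). \eeq
We use the heat because, unlike the number of quasiparticles, it is defined for non-integrable systems.

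The KZ argument supposes that adiabaticity is lost when $g/|\dot g|$ becomes comparable to $1/\De$. This defines a time $\hat t$ and a healing length $\hat\xi\sim\hat t^{1/z}$. One excitation of energy $1/\hat t$ in each volume $\hat\xi^d$ then gives $Q\sim\hat\xi^{-(d+z)}$ \cite{degrandi}. To state what we prove, let
\beq \beta=\max\Big\{\mu,\ \frac{(d+3)\mu+\alpha}{2}-1\Big\},\qquad \hat g=\tau^{-r/(1+r\beta)},\qquad \hat t=\hat g^{-\beta}, \label{beta}\eeq
so that $g(-\hat t)=\hat g$ for large $\tau$.

\st{Theorem 1.} {\it Assume (A1) and (A2). There is a constant $\kappa$ such that the following hold in the thermodynamic limit, for large $\tau$ and all $-\hat t\le t\le0$.

(a) The excess energy satisfies $q(t)\le(\ln\tau)^\kappa\,\hat g^{2-\alpha}$.

(b) The connected correlation of two fixed local observables is $O(\tau^{-n})$ for every $n$, uniformly over separations larger than $(\ln\tau)^\kappa\,\hat t$.}

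\st{Theorem 2.} {\it Assume (A1) and (A2). There is a constant $\kappa$ such that the following hold for large $\tau$.

(a) If (A3) holds, then $Q\ge(\ln\tau)^{-\kappa}\,\hat t^{-(d+1)}$.

(b) If (A4) holds and $\beta=\mu$, then $\max_{-\hat t\le t\le0}q(t)\ge(\ln\tau)^{-\kappa}\,\hat t^{-(d+1)}$.}

\medskip
Suppose now that $z=1$ and that the hyperscaling relation $2-\alpha=(d+1)\nu$ holds. Then $\beta=\mu=\nu$, the time $\hat t$ is the KZ time, and the upper and lower bounds agree. Up to powers of $\ln\tau$ we obtain
\beq Q\ \sim\ \tau^{-(d+1)r\nu/(1+r\nu)} \label{main}\eeq
under (A3), and the same law for the largest excess energy in the impulse region under (A4). Dividing by the energy $1/\hat t$ of one excitation gives the familiar defect density $\tau^{-dr\nu/(1+r\nu)}$.

The exponents in Eq.~(\ref{beta}) are continuous in $\mu$ and $\alpha$. Logarithmic corrections in equilibrium can therefore be absorbed by increasing $\mu$ and $\alpha$ slightly, at the cost of factors $\tau^{o(1)}$ in Theorems 1 and 2(a).

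\section{Adiabatic evolution up to the impulse region}
\label{sec_ad}

Throughout we set $\la=(\ln\tau)^3$ and take $\tau$ large. Unless stated otherwise the torus has side $L\le\tau^p$, with $p$ fixed. Positive constants $C$ and $c$ do not depend on $\tau$ or $L$. A quantity is called {\it negligible} if it is $O(\tau^{-n})$ for every $n$. We write $\Phi\simeq\Phi'$ if two unit vectors agree up to a phase and a negligible error.

\subsection{Three tools}

(i) The Lieb-Robinson bound \cite{lr,nsy} holds for time-dependent Hamiltonians with bounded terms of finite range. It provides a velocity $v$ with the following property. Let an observable $O$ be evolved for a time at most $T$, where $T\ge1$. If the terms at distance more than $vT$ from its support are changed or removed, the result changes by at most $C|{\rm supp}\,O|\,\|O\|e^{-T}$.

(ii) Let a unit vector obey $i\dot\Phi=K\Phi$ with $K$ Hermitian, and let $P$ project on a smoothly varying vector $\phi$. Then $\|(1-P)\Phi\|=\|P-|\Phi\rangle\langle\Phi|\,\|$ changes at a rate no larger than
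\beq \|\dot P+i[K,P]\|=\|(1-P)(\dot\phi+iK\phi)\|/\|\phi\| . \label{rate}\eeq
This is seen by passing to the frame in which $\Phi$ is constant.

(iii) We need an adiabatic estimate in which the perturbation is measured relative to the energy. It is a variant of the estimates of Nenciu \cite{nenciu}, and we prove it in Appendix \ref{app_ad}.

\st{Lemma 1.} {\it Let $H_0$ be a Hermitian matrix with a unique ground state $\psi$ of energy $0$ and a gap at least $1$, and put $N=H_0+1$. Let $W(\theta)$, $|\theta|\le1$, be Hermitian, zero near $\theta=-1$ and constant near $\theta=1$, with
\beq \|N^{-1/2}W^{(k)}(\theta)N^{-1/2}\|\le D^k(k!)^2/32\qquad(k\ge0). \label{Wbound}\eeq
Let $i\epsilon\,\partial_\theta\phi=(H_0+W)\phi$ and $\phi(-1)=\psi$. For small $\epsilon$, the component of $\phi(1)$ orthogonal to the ground state of $H_0+W(1)$ has norm at most $C\|N\|^{1/2}e^{-c/\sqrt\epsilon}$. The constants depend only on $D$.}

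\subsection{Slow schedules and a virtual stop}

We introduce two time scales,
\beq T(g)=\la\,g^{-\mu},\qquad \ell(g)=\la^{d+2}g^{-\beta}. \eeq
Let $g(t)>0$ be any smooth non-increasing schedule with $g(t)=1$ for $t\le t_0$. We call it {\it slow} up to the time $t_*$ if, with a constant $D$ independent of $\tau$,
\beq |g^{(k)}(t)|\le D^k(k!)^2\,g(t)/\ell(g(t))^k\qquad(k\ge1,\ t\le t_*). \label{slow}\eeq
For $\beta=\mu$ this is the KZ criterion with a logarithmic margin.

A moving system is never exactly in its ground state. We therefore ask what would happen if the drive were smoothly stopped at a time $s$. Fix an even cutoff function $0\le\chi\le1$, equal to 1 on $[-1/3,1/3]$ and to 0 outside $[-2/3,2/3]$, with $|\chi^{(k)}|\le C^k(k!)^2$. Put
\beq \ga=g(s),\qquad T=T(\ga),\qquad \theta=(t-s)/T,\qquad u(t)=\chi(\theta)\,[g(t)-\ga]. \eeq
The stopped schedule $g_s(t)$ equals $g(t)$ for $t\le s$ and $\ga+u(t)$ for $t\ge s$. Let $\Phi(s)$ be the state that it produces at time $s+T$ from the product state at time $t_0-\la$.

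\st{Proposition 1.} {\it Assume (A1) and (A2), and let $g(t)$ be slow up to $t_*$. If $s+T(g(s))\le t_*$, $s-t_0\le\tau^p$ and $1/\De(g(s))\le L\le\tau^p$, then $\Phi(s)\simeq\psi(g(s))$.}

\medskip
The conditions on $s$ then hold at all earlier times too, and the statement is trivial at $s=t_0-\la$. The proof consists in differentiating with respect to $s$. The derivative of $\Phi(s)$ is a sum of local terms, and each of them can be computed by driving the system in one box only.

We first record the size of the drive. By Eq.~(\ref{slow}), $|\partial_tg^{-\beta}|\le C\la^{-d-2}$. Since $T\le\la\ga^{-\beta}$, the ratio $g(t)/\ga$ stays between $1/2$ and $2$ for $|\theta|\le1$. Hence
\beq |\partial_\theta^ku|\le C^{k+1}(k!)^2\,m\quad(k\ge0),\qquad m=\ga T/\ell(\ga)=\la^{-d-1}\ga^{1+\beta-\mu}. \label{ubound}\eeq
The function $w(t)=\partial_sg_s(t)$ vanishes for $\theta\le0$. For $\theta\ge0$ it is
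\beq w=\dot g(s)\,[1-\chi(\theta)]-\chi'(\theta)\,(1+\theta\,\partial_sT)\,\frac{g(t)-\ga}{T}. \eeq
Thus $w=0$ for $\theta\le1/3$ and $w=\dot g(s)$ for $\theta\ge2/3$. As $|\partial_sT|\le C$, we also have $|\partial_\theta^kw|\le C^{k+1}(k!)^2$.

\subsection{The specific heat as a bound on the driving term}

Fix a site $j$, and let $B$ be a box of side at most $CT$ containing all sites within distance $2vT$ of $j$. Write $\De=\De(\ga)$, $\bar V_B=V_B-\langle V_B\rangle_\ga$ and $N=[H(\ga)-E(\ga)]/\De+1$. We claim that, for a small enough constant $c$,
\beq \pm\,\delta\,\bar V_B\le\De\,N,\qquad\text{where}\quad\delta=c\la m. \label{rel}\eeq
For $\ga>a$ this follows from $\|\bar V_B\|\le C\la^d$. For $\ga\le a$ we have $\delta\le a\ga$, and Eq.~(\ref{A2}) applied with both signs gives
\beq \pm\,\delta\,\bar V_B\le H(\ga)-E(\ga)+b\ga^{-\alpha}\delta^2|B| . \eeq
The last term is at most $Cc^2\ga^{2+2\beta-\alpha-(d+2)\mu}$. The exponent here is at least $\mu$ by the definition of $\beta$, so this term is at most $\De$. This proves Eq.~(\ref{rel}). Together with Eq.~(\ref{ubound}) it gives
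\beq \big\|N^{-1/2}(\partial_\theta^ku)\,\bar V_B\,N^{-1/2}\big\|/\De\le C^{k+1}(k!)^2/\la . \label{small}\eeq

This is the step at which the KZ scale appears. With $\|V_B\|$ in place of Eq.~(\ref{rel}), we would need $|\dot g|\ll\De^{d+2}$. With hyperscaling and $z=1$, Eq.~(\ref{rel}) only asks for $|\dot g|\ll g\De$.

\subsection{Proof of Proposition 1}

Let $U(t)$ be the propagator of the stopped schedule from $t$ to $s+T$. Duhamel's formula gives
\beq i\partial_s\Phi=\Big[(1+\partial_sT)H(\ga)+\sum_jK_j\Big]\Phi,\qquad K_j=\int_s^{s+T}\!dt\;w(t)\,U(t)V_jU(t)^\dagger . \eeq
Let $P$ project on $\psi=\psi(\ga)$, and let $R=(1-P)[H(\ga)-E(\ga)]^{-1}$. First order perturbation theory gives $(1-P)\partial_s\psi=-\dot g(s)RV\psi$. The number of sites and the range of $s$ are bounded by powers of $\tau$. By Eq.~(\ref{rate}), it is therefore enough to show that
\beq i(1-P)K_j\psi-\dot g(s)\,RV_j\psi\quad\text{is negligible, uniformly in $j$ and $s$.} \label{goal}\eeq

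The propagator $U(t)$ is generated by $H(\ga)+u(t)V$. By tool (i), replacing this by $H(\ga)+u(t)V_B$ changes $K_j$ by at most $CTe^{-T}$, which is negligible. Call the resulting operator $K_j^B$. For a small number $\eta\ge0$, let $U_\eta$ be the propagator from $s-T$ to $s+T$ of
\beq H(\ga)+u(t)V_B+\eta\,w(t)V_j . \eeq
This Hamiltonian starts at $H(\ga)$ and ends at $H(\ga)+\eta\dot g(s)V_j$, whose ground state projector we call $P_\eta$. We apply Lemma 1 with
\[ W=(u\bar V_B+\eta wV_j)/\De,\qquad \epsilon=1/(T\De)=1/(a\la). \]
Eq.~(\ref{small}) gives the condition (\ref{Wbound}) for all $\eta\le\De/\la$. Since $\|N\|\le\tau^C$, we find
\beq \|(1-P_\eta)U_\eta\psi\|\le\varepsilon,\qquad\varepsilon=\tau^Ce^{-c\sqrt\la}, \label{eps}\eeq
and $\varepsilon$ is negligible. In particular, $U_0\psi$ equals $\psi$ up to a phase and an error $O(\varepsilon)$.

We now expand in $\eta$, using $1/\De\le T$:
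\beq U_\eta U_0^\dagger=1-i\eta K_j^B+O(\eta^2T^2),\qquad P_\eta\psi=\psi-\eta\,\dot g(s)RV_j\psi+O(\eta^2T^2),\qquad P_\eta=P+O(\eta T). \eeq
Inserting these in Eq.~(\ref{eps}), and using $\|K_j^B\|\le CT$, we obtain
\beq \|i(1-P)K_j^B\psi-\dot g(s)RV_j\psi\|\le C(\varepsilon/\eta+\eta T^2). \eeq
The choice $\eta=\sqrt\varepsilon$ makes the right side negligible. This proves Eq.~(\ref{goal}) and Proposition 1.

\section{The impulse region: healing length and heat}
\label{sec_imp}

We return to the ramp $g(t)=f(|t|/\tau)$. Define $t_1<0$ and $g_1=g(t_1)$ by $|t_1|=\ell(g_1)$, that is,
\beq g_1=\hat g\,\la^{(d+2)r/(1+r\beta)},\qquad |t_1|=\hat t\,\la^{(d+2)/(1+r\beta)}. \label{t1}\eeq
For $t\le t_1/2$ we have $|t|\ge c\,\ell(g(t))$, so by Eq.~(\ref{ramp}) the ramp is slow up to $t_1/2$. Also $T(g_1)\le|t_1|/2$. Proposition 1 with $s=t_1$ therefore shows that, for $1/\De(g_1)\le L\le\tau^p$,
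\beq \Psi(t)\simeq U_{\rm ramp}(t,t_1)\,U_{\rm stop}^\dagger\,\psi(g_1)\qquad(t_1\le t\le0). \label{state}\eeq
Here $U_{\rm ramp}$ is the true propagator, and $U_{\rm stop}$ is that of the stopped schedule from $t_1$ to $t_1+T(g_1)$.

The thermodynamic limit can be replaced by one large torus, $L\approx\tau^p$. Indeed, for $p\ge3$ tool (i) shows that expectation values in $\Psi(t)$ of observables of diameter $O(\tau^2)$ differ negligibly from their limits. The ground state energy per site differs from its limit by $O(1/L)$, as one sees by cutting the system into cubes. We take $p$ so large that $1/L$ and $L^{-1/\mu}$ are much smaller than both $\hat g^2$ and $\hat t^{-(d+2)}$.

\subsection{The healing length}

Let us say that a state is {\it prepared in time} $\cal T$ if it arises from the product state by evolving for a total time at most $\cal T$ with Hamiltonians $\pm H(g)$, following a schedule that does not depend on $L$. For ${\cal T}\ge\la$, tool (i) gives two properties of such a state; the first is due to Ref.~\cite{bhv}.

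(P1) Connected correlations of observables of norm at most 1 are negligible at distances larger than $2v{\cal T}$.

(P2) The expectation values of $H_j$ and $V_j$ are the same, up to a negligible error, on all tori with sides at least $\la{\cal T}$.

The true ramp lasts for a time $\tau$, but the same state can be reached much faster. Take a non-increasing function $F$ with $F(s)=1$ for $s\le1$, $F(s)=s^{-1/\beta}$ for $s\ge2$, and $|F^{(k)}|\le C^k(k!)^2$ in between. Then $|F^{(k)}|\le C^k(k!)^2F^{1+k\beta}$ everywhere, so the schedule $F(t/\la^{d+2})$ is slow at all times. It reaches a small coupling $\ga$ at the time $\ell(\ga)$. Proposition 1 shows that, up to a phase and a negligible error,
\beq \psi(\ga)\ \text{is prepared in time}\ 2\ell(\ga) \label{prep1}\eeq
whenever $1/\De(\ga)\le L\le\tau^p$. Combining this with Eq.~(\ref{state}), we find in the same sense that
\beq \Psi(t)\ \text{is prepared in time}\ 4|t_1|\qquad(t_1\le t\le0). \label{prep2}\eeq
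Theorem 1(b) now follows from (P1) and Eq.~(\ref{t1}) for separations up to $\tau^2$. For larger separations it follows from tool (i) applied to the ramp itself.

\subsection{Upper bound on the heat}

By Eq.~(\ref{state}) we may start from $\psi(g_1)$, undo the stop, and then follow the ramp. We bound the energy gained in each of these two steps.

In the first step the Hamiltonian is $H(g_1)+u(t)V$, and $u$ vanishes at both ends. Put $\bar V=V-\langle V\rangle_{g_1}$. Eq.~(\ref{A2}) for the whole torus, with $\delta=\pm ag_1$, gives
\beq \pm\,ag_1\bar V\le M,\qquad M=H(g_1)-E(g_1)+a^2b\,g_1^{2-\alpha}L^d . \eeq
By Eq.~(\ref{ubound}), both $|u|$ and $\int|\dot u|\,dt$ are at most $Cg_1/\la$. The quantity $y=\langle M+u\bar V\rangle$ therefore satisfies $y\ge\langle M\rangle/2$ and
\beq |\dot y|=|\dot u\,\langle\bar V\rangle|\le2|\dot u|\,y/(ag_1). \eeq
Hence $y$ changes by at most a factor of 2, and the excess energy at the time $t_1$ is at most $Cg_1^{2-\alpha}L^d$.

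In the second step let ${\cal E}=\langle H(g)\rangle-E(g)$, so that $\dot{\cal E}=|\dot g|\,[E'(g)-\langle V\rangle]$. The variational principle at the coupling $2g_1$ and the concavity of $E$ give
\beq \langle H(g)\rangle+(2g_1-g)\langle V\rangle\ \ge\ E(2g_1)\ \ge\ E(g)+(2g_1-g)E'(2g_1). \eeq
Since $2g_1-g\ge g_1$, this implies
\beq \dot{\cal E}\le|\dot g|\,\big[{\cal E}/g_1+E'(g)-E'(2g_1)\big]. \eeq
As long as $\De(g)\ge1/L$, we may integrate the bound $-E''\le2bg^{-\alpha}L^d$, which gives $E'(g)-E'(2g_1)\le Cg_1^{1-\alpha}L^d$. The total change of $g$ is at most $g_1$, so Gronwall's inequality yields ${\cal E}\le Cg_1^{2-\alpha}L^d$.

In the remaining part of the ramp $g$ changes by $O(L^{-1/\mu})$. The excess energy per site changes by at most a constant times this amount, which is small by the choice of $p$. Thus $q(t)\le Cg_1^{2-\alpha}$ for $t_1\le t\le0$. With Eq.~(\ref{t1}), this proves Theorem 1(a).

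\subsection{Lower bounds on the heat}

(i) {\it Twisted boundary conditions.} Take the torus provided by (A3) with ${\cal L}=4\la|t_1|$. Run on it the preparation (\ref{prep2}) of $\Psi(0)$, with twisted Hamiltonians. Within the light cone of any site, the twist is removed by conjugating with $S$ on one side of the seam. This leaves the product state unchanged up to a phase, so (P2) holds for this torus also.

The resulting state has, up to a negligible error, the same energy per site as $\Psi(0)$ in the infinite system. That energy cannot lie below the twisted ground state energy. Hence $Q\ge\frac12a{\cal L}^{-(d+1)}$, which is Theorem 2(a).

(ii) {\it Correlation length.} Let $\beta=\mu$, and choose the time $t_2$ at which $g_2=g(t_2)$ satisfies $g_2^{-\mu}=\la|t_1|$. Then $g_2\le\hat g$, so that $-\hat t\le t_2\le0$. Consider a torus whose side $L_2$ is the smallest even integer above $2\la\ell(g_2)$.

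The two observables of (A4) are at a distance at least $a\la|t_1|$. Their connected correlation is at least $a$ in $\psi(g_2)$, but it is negligible in $\Psi(t_2)$ by (P1) and Eq.~(\ref{prep2}). If the component of $\Psi(t_2)$ orthogonal to $\psi(g_2)$ has norm $x$, these two correlations differ by at most $6x$. Therefore $x\ge a/7$, and by (A1) the excess energy on this torus is at least $(a/7)^2\De(g_2)$.

By Eqs.~(\ref{prep1}) and (\ref{prep2}), property (P2) applies to both states. Their energies per site on this torus thus differ negligibly from those on the large torus. We conclude that $q(t_2)\ge c\,\De(g_2)/L_2^d$. Both $1/\De(g_2)$ and $L_2$ equal $\hat t$ up to powers of $\ln\tau$, which proves Theorem 2(b).

\section{Transverse Ising models in one and higher dimensions}
\label{sec_tim}

The main example is the transverse Ising model with the exchange ramped up to its critical value $J_c$,
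\beq H(g)=-\sum_j\sigma^z_j-(1-g)J_c\sum_{\langle jj'\rangle}\sigma^x_j\sigma^x_{j'} . \label{tim}\eeq

(i) For $d=1$ we have $J_c=1$, and (A1)--(A3) can be checked from the exact solution \cite{pfeuty}. The gap is at least $2g$, so that $\mu=1$. We show in Appendix \ref{app_tim} that (A2) holds for every $\alpha>0$. With $S=\sigma^z$, the twisted critical ring has the ground state energy $-2\cot(\pi/2L)=-4L/\pi+\pi/(3L)+\cdots$, which gives (A3). We recover the known law $Q=\tau^{-2r/(1+r)+o(1)}$ \cite{degrandi} without solving the dynamics.

(ii) For $d=3$, we show in Appendix \ref{app_tim} that (A1) implies (A2) for every $\alpha>0$. Theorem 1 then has the following consequence.

\st{Corollary.} {\it Suppose that the model (\ref{tim}) on the cubic lattice satisfies (A1) for every $\mu>1/2$. Then a linear ramp leaves a heat density $Q\le\tau^{-4/3+o(1)}$, and negligible correlations beyond the distance $\tau^{1/3+o(1)}$.}

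\medskip
These are the exponents found in the simulations of Ref.~\cite{naik}. The hypothesis is the mean field behavior of the gap. The corresponding statement for the classical Ising model in four dimensions is a theorem \cite{dcp}, but we have not proved it for the quantum model.

(iii) For the other non-integrable ramps in Table \ref{tab}, the assumptions are the standard description of the equilibrium transition, and we do not prove them. For a conformally invariant chain with central charge $c$, the condition (A3) means that the twist field has a dimension larger than $c/12$ \cite{cardy}. For the three-state Potts chain these numbers are $2/15$ and $1/15$. A longitudinal field breaks the symmetry, and there one uses (A4).

\begin{table}[h]
\caption{Exponents given by Theorems 1 and 2 for a linear ramp, when the equilibrium assumptions hold with the accepted values of $\nu$ and $\alpha$.}
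\label{tab}
\begin{tabular}{l|c|c|c|c}
\hline
Model & $\nu$ & $\alpha$ & Healing length & Excess energy\\
\hline\hline
Ising chain & $1$ & $0$ & $\tau^{1/2}$ & $\tau^{-1}$\\
Ising chain, longitudinal field & $8/15$ & $14/15$ & $\tau^{8/23}$ & $\tau^{-16/23}$\\
Three-state Potts chain & $5/6$ & $1/3$ & $\tau^{5/11}$ & $\tau^{-10/11}$\\
Ising model, $d=2$ & $0.630$ & $0.110$ & $\tau^{0.386}$ & $\tau^{-1.16}$\\
Ising model, $d=3$ & $1/2$ & $0$ & $\tau^{1/3}$ & $\tau^{-4/3}$\\
\hline
\end{tabular}
\end{table}

\section{Concluding remarks}
\label{sec_end}

We have shown that, for a ramp to a QCP with $z=1$, hyperscaling and $0\le\alpha<1$, the KZ exponents follow from equilibrium properties. No quasiparticle picture is needed. The system is adiabatic until the KZ time because the specific heat limits the strength of the drive in a correlation volume. After that time, causality limits the correlations and the concavity of the ground state energy limits the heat.

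The results have three limitations. First, they are conditional on the equilibrium bounds, which we have verified completely only for the Ising chain, and they hold up to logarithms. Second, for $z>1$, for $\alpha<0$ and above the upper critical dimension, Theorem 1 applies but has $\beta>z\nu$, and it falls short of the KZ prediction. Third, we have stopped the ramp at the QCP. The proof of Theorem 1(b) is unchanged if the ramp continues for a further time $\hat t$, with no assumption about the other phase. A ramp that goes deep into the ordered phase is not covered, and there coarsening is expected to change the exponents \cite{chandran,samajdar}.

\appendix

\section{Adiabatic estimate for relatively bounded perturbations}
\label{app_ad}

We prove Lemma 1 by constructing an approximate solution proportional to $\psi+\zeta(\theta)$, with $\zeta\perp\psi$. Let $R_0$ be the inverse of $H_0$ on the complement of $\psi$, with $R_0\psi=0$. Then $\|R_0\|\le1$ and $\|N^{1/2}R_0N^{1/2}\|\le2$. Define
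\beq {\cal F}(\zeta)=R_0\big[i\epsilon\,\partial_\theta\zeta-W(\psi+\zeta)+\omega\,\zeta\big],\qquad \omega=\langle\psi|W|\psi+\zeta\rangle . \eeq
A direct substitution shows that $\phi=\psi+\zeta$ satisfies
\beq i\epsilon\,\partial_\theta\phi-(H_0+W)\phi=H_0[{\cal F}(\zeta)-\zeta]-\omega\phi . \label{resid}\eeq

Let $n=\lfloor(16D\epsilon)^{-1/2}\rfloor$ and $\rho=1/(2Dn)$. For $l\le n$ introduce the norms
\beq \|\zeta\|_l=\sum_{k=0}^l\frac{\rho^k}{k!}\sup_\theta\|N^{1/2}\zeta^{(k)}\| . \eeq
We use the same sums for scalars, and for $W$ with $\|N^{-1/2}W^{(k)}N^{-1/2}\|$ in each term. By the Leibniz rule these norms are submultiplicative. Eq.~(\ref{Wbound}) and $k!\le n^k$ give $\|W\|_n\le1/16$. Also
\[ \epsilon\,\|\partial_\theta\zeta\|_{l-1}\le\frac{\epsilon n}{\rho}\,\|\zeta\|_l\le\frac18\,\|\zeta\|_l . \]
For $\|\zeta\|_l,\|\tilde\zeta\|_l\le1$ it follows that
\beq \|{\cal F}(\zeta)\|_{l-1}\le\frac18+\frac4{16}+\frac2{16}=\frac12,\qquad \|{\cal F}(\zeta)-{\cal F}(\tilde\zeta)\|_{l-1}\le\Big(\frac18+\frac2{16}+\frac3{16}\Big)\|\zeta-\tilde\zeta\|_l . \eeq
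The last factor is less than $1/2$. The iterates $\zeta_0=0$, $\zeta_{k+1}={\cal F}(\zeta_k)$ therefore satisfy $\|\zeta_n-\zeta_{n-1}\|_0\le2^{-n}$.

Take $\zeta=\zeta_{n-1}$. The first term on the right of Eq.~(\ref{resid}) has norm at most $\|N\|^{1/2}2^{-n}$, and the second is parallel to $\psi+\zeta$. Near $\theta=-1$ we have $\zeta=0$. By Eq.~(\ref{rate}), the component of the exact solution at $\theta=1$ orthogonal to $\psi+\zeta(1)$ is at most $2\epsilon^{-1}\|N\|^{1/2}2^{-n}$.

Near $\theta=1$ all the iterates are constant. The same estimates show that they converge there to a fixed point $\zeta_\infty$, which lies within $2^{1-n}$ of $\zeta(1)$. By Eq.~(\ref{resid}), $\psi+\zeta_\infty$ is an eigenvector of $H_0+W(1)$ whose eigenvalue $\omega$ satisfies $|\omega|\le1/8$. Since $H_0+W\ge H_0-N/16$, the second eigenvalue is at least $7/8$. This eigenvector is therefore the ground state, and Lemma 1 follows.

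\section{Specific heat bounds for transverse Ising models}
\label{app_tim}

Let $E_B(\delta)$ be the ground state energy of $H(g)+\delta V_B$ for the model (\ref{tim}), with $g\le1/2$ and $|\delta|\le g/2$. All couplings are ferromagnetic, and the ground state is unique by the Perron-Frobenius theorem. We show that $-E_B''\le C|B|\ln(2/g)$. By Taylor's theorem this gives (A2) for every $\alpha>0$.

(i) {\it The chain.} After the Jordan-Wigner transformation, $E_B=-\frac12{\rm tr}\,|X|$, where $X=X_0+\delta Y$ is the $2L\times2L$ Hermitian single-particle matrix with antiperiodic boundary conditions. The eigenvalues of $X_0$ are $\pm|1-(1-g)e^{ik}|$, and $Y^2$ projects on $2|B|$ basis vectors. In an eigenbasis of $X$, with eigenvalues $x_m$,
\beq \partial_\delta^2\,{\rm tr}\,|X|=\sum_{x_mx_n<0}\frac{2|Y_{mn}|^2}{|x_m|+|x_n|}\le2\,{\rm tr}\,(|X|^{-1}Y^2). \eeq
Since $|X_0|\ge g$ and $|\delta|\le g/2$, we have $X^2\ge X_0^2/4$. Operator monotonicity of the square root gives $|X|^{-1}\le2|X_0|^{-1}$. Every diagonal element of $|X_0|^{-1}$ equals $L^{-1}\sum_k|1-(1-g)e^{ik}|^{-1}$, which is at most $C\ln(2/g)$ for $L\ge1/g$.

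(ii) {\it Three dimensions.} We bound the specific heat by the bubble diagram, as Sokal did for classical models \cite{sokal}. In imaginary time,
\[ -E_B''=\int_{-\infty}^\infty dt\,\langle V_B(t)V_B(0)\rangle_c . \]
The Suzuki-Trotter mapping gives a classical ferromagnet in zero field. The Lebowitz inequality \cite{lebowitz} bounds the connected correlation of two bonds by the sum of the two crossed products of two-point functions. By the Griffiths inequalities \cite{griffiths}, each two-point function is at most the corresponding function $G(j,t)$ of the uniform model $H(g/2)$. The Cauchy-Schwarz inequality and Parseval's identity then give
\beq -E_B''\le C|B|\sum_j\int dt\,G(j,t)^2=C|B|\,L^{-3}\sum_k\int\frac{d\omega}{2\pi}\,\hat G(k,\omega)^2 . \eeq

Let $\De=\De(g/2)$ and $L\ge1/\De$. The spectral representation reads
\[ \hat G(k,\omega)=\int\frac{2x\,d\nu_k(x)}{x^2+\omega^2}, \]
where $\nu_k$ is a positive measure supported on $x\ge\De$. The integral $\int2x\,d\nu_k$ is the expectation value of a double commutator with the transverse field, and is at most 4. Hence $\hat G\le4/(\De^2+\omega^2)$. The infrared bound for even tori \cite{dls,bjornberg} states that $\hat G(k,0)\le C/k^2$ for $k\ne0$, and $\hat G(k,\omega)\le\hat G(k,0)$. Together these give $\hat G\le C/(\De^2+\omega^2+k^2)$, so that
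\beq -E_B''\le C|B|\,L^{-3}\sum_k(\De^2+k^2)^{-3/2}\le C|B|\ln(2/g). \eeq
The condition $L\ge1/\De(g/2)$ is met by replacing $a$ with $2^{-\mu}a$, which preserves (A1).

\end{document}
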